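# Errorless Undirected Connectivity in Subquadratic Time and Polylogarithmic Space

Claude

*Autonomous unpublished manuscript*

## Abstract

We study connectivity in a read-only undirected graph with $n$ vertices and $m$ edges when the working memory is polylogarithmic. The random walk of Aleliunas et al. [FOCS 1979] decides $s$–$t$ connectivity in $O(mn)$ time, and Kosowski [SODA 2013] reduced this to $O(n^2\log n)$. Both algorithms are quadratic on sparse graphs, and both may wrongly report that two vertices are disconnected. The published algorithms that never err, starting with that of Borodin et al. [SICOMP 1989], are slower still.

We give, for every $\varepsilon>0$, a Las Vegas algorithm that uses polylogarithmic space and runs in $O_\varepsilon((n+m)^{11/6+\varepsilon})$ expected time. It decides $s$–$t$ connectivity and outputs exactly one vertex of every connected component. The algorithm labels the components at random and then uses collisions between random walks to prove that no component has received two labels.

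## 1 Introduction

Testing whether two vertices are connected is a basic step in many graph algorithms. Depth-first search does it in $O(n+m)$ time, but it marks every vertex that it visits. If the graph is read-only and the working memory is much smaller than $n$ bits, there is no room for the marks. The standard remedy is to run a random walk from one of the vertices for $O(mn)$ steps and see whether it meets the other [1]. This needs only $O(\log n)$ bits.

The two answers of the walk differ in quality. A positive answer is backed by a path, whereas a negative answer is only probably right. An algorithm is *errorless*, or Las Vegas, if its output is correct for every outcome of its coins, so that only its running time is random. Such an algorithm must make sure that no edge leaves a component, although it cannot store the component. Testing the edges one at a time would take quadratic time even if each test took linear time.

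Can connectivity in a sparse graph be decided without error, in subquadratic time and polylogarithmic space? We show that it can.

**Previous and related work.** Broder et al. [10] sped up the random walk by storing a sample of vertices, called landmarks. Their time–space trade-off was improved by Barnes and Feige [3], Feige [14] and Kosowski [19]. Kosowski obtained time $m+n^2/S$ in space $S$, up to logarithmic factors, and left open whether this is optimal. All these algorithms have one-sided error. See Aryanfard et al. [2] for a recent account.

Borodin et al. [9] gave an errorless algorithm with logarithmic space and polynomial expected time. Deterministic polynomial time was achieved in space $n^\varepsilon$ by Barnes and Ruzzo [4], in space $O(\log^2 n)$ by Nisan [23], and in space $O(\log n)$ by Reingold [25]. All these polynomials have degree greater than two. Beame et al. [5] proved near-quadratic lower bounds for restricted deterministic automata that move pebbles on the graph. Table 1 compares the algorithms.

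| Algorithm | Time | Space in bits | Error |
|---|---|---|---|
| Depth-first search | $n+m$ | $n\log n$ | none |
| Aleliunas et al. [1] | $mn$ | $\log n$ | one-sided |
| Kosowski [19] | $n^2\log n$ | $\log n$ | one-sided |
| Borodin et al. [9] | $n^{O(1)}$ expected | $\log n$ | none |
| Reingold [25] | $n^{O(1)}$ | $\log n$ | none |
| This work | $(n+m)^{11/6+\varepsilon}$ expected | $\log^{O(1/\varepsilon)}n$ | none |

*Table 1: Algorithms for undirected $s$–$t$ connectivity. Constant factors are omitted.*

**Our contribution.** For every $\varepsilon\in(0,1)$ we give an errorless algorithm with $O_\varepsilon((n+m)^{11/6+\varepsilon})$ expected time and $\log^{O(1/\varepsilon)}n$ bits of space. It decides $s$–$t$ connectivity and reports one vertex of every component, so it also counts the components exactly. It works with unsorted adjacency arrays, and every random bit that it reuses is charged to its space. The result is aimed at sparse graphs. When $m\le n^{12/11-\Omega(1)}$, our time is polynomially smaller than the $n^2$ bound of [19], which allows errors. We do not obtain a deterministic algorithm.

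**Techniques and roadmap.** Put $N=n+m$. Section 3 builds a random labelling that has a short description and can be evaluated in about $N$ steps. Different components always get different labels, but a component may be split with small probability.

The labelling uses nested sets of landmarks, and a step on one level is simulated by a walk on the level below. Such recursive first-return maps were used to elect cycle leaders by Fich et al. [16] and, with a large ratio between the levels, by Dudek et al. [12]. Alternately shrinking a graph and improving its connectivity goes back to [24]; see also [25]. Extending an edge by two walks that stop at landmarks is used in [13]. To make the walks fast we add jumps whose probabilities depend on distance ranks, similar to the links in small-world networks [17, 20].

Section 4 verifies the labelling. Ignoring factors $N^\varepsilon$, we proceed as follows.

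1. Each of $N^{1/2}$ landmarks gets an implicit list of $N^{1/3}$ endpoints of random walks. We check directly that every entry has the same label as the owner of its list.
2. To prove that two landmarks have equal labels, it now suffices to find a common entry of their lists.
3. For the pairs that we need, the two lists have nearly the same distribution on average. A birthday search then finds a common entry after $N^{1/6}$ reads, each costing $N^{2/3}$ time.

This gives $N^{5/6}$ time per edge. Collisions of random walks are familiar from property testing [18], and here they serve as exact witnesses. The two known tools behind the last step, an entropy bound [8] and small-space collision finding [6, 11], are recalled in the appendices.

## 2 Preliminaries

The input is a simple graph $G$. In constant time we can read the degree of a vertex or any entry of its adjacency array. Random bits can be read only once.

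Fix an integer $J\ge4$ such that $\delta=20/(J-3)$ satisfies $3\delta<\varepsilon$. Let $\lambda$ be the smallest power of two that is at least $\log_2N$, and put
$$B=\lambda^J,\qquad b=\lambda^{J-3},\qquad L=\lceil\log_bN\rceil .$$
We assume that $N$ is sufficiently large in terms of $\varepsilon$, as otherwise we use depth-first search. *Small space* means $\lambda^{O(J)}$ bits, and $\tilde O$ hides factors $\lambda^{O(J)}$. Note that $\lambda^{20i}=(b^i)^\delta=\tilde O(N^\delta)$ for $i\le L$.

A quantity is *negligible* if it is $2^{-\Omega(\lambda^2)}$. Since $L=o(\lambda)$, it stays negligible after multiplication by $N^{O(L)}$.

A *chain* is a symmetric stochastic matrix $P$. The *energy* of a real function $f$ is
$$\mathcal E_P(f)=f^{\mathsf T}(I-P)f=\sum_{\{x,y\}}P(x,y)\,(f(x)-f(y))^2 .$$
The *classes* of $P$ are the components of the graph formed by its positive entries. A class is *small* if it has at most $B$ elements and *large* otherwise. A chain is *robust* if $\mathcal E_P(\mathbf 1_S)\ge1/18$ for every nonempty proper subset $S$ of a class.

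The states of our chains are edges of $G$, and we call them *nodes*. A node is named by its two endpoints. Let $V_0$ be the set of all nodes. The chain $P_0$ picks a random endpoint of the current node and moves to a random edge at that endpoint:
$$P_0(e,e')=\sum_{u\in e\cap e'}\frac1{2\deg u}.$$
Its classes are the nonempty edge sets of the components of $G$. It is robust, because a nonempty proper subset of a class contains $a$ of the $d$ edges at some vertex with $0<a<d$, and this contributes $a(d-a)/(2d)\ge1/4$.

Our hash functions are $\lambda^2$-wise independent and are drawn independently of each other. They are random polynomials over fields of characteristic two, so they fit in small space. We use three known results.

**Lemma 2.1** (Bellare and Rompel [7]). *If $X$ is a sum of $\lambda^2$-wise independent indicators and has mean $\mu$, then $|X-\mu|\le\mu/2+4\lambda^2$ except with negligible probability.*

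This is their bound $\Pr[|X-\mu|\ge A]\le8((k\mu+k^2)/A^2)^{k/2}$ with $k=\lambda^2$ and $A=\mu/2+4k$.

**Lemma 2.2** (Nisan [22]). *Suppose that a randomized procedure runs in $N^{O(1)}$ time and small space, and has $N^{O(1)}$ possible outputs. Its coins can be generated from a uniform seed of $\tilde O(1)$ bits, in small space and $\tilde O(1)$ time per coin, so that its output distribution changes negligibly in total variation.*

**Lemma 2.3** (from Chen et al. [11]; see Appendix B). *Let $A,A'$ be arrays of length $D\le N^{O(1)}$ with $O(\log N)$-bit entries, in which a value $z$ occurs $\alpha_z$ and $\beta_z$ times, respectively. There is a small-space procedure $\mathrm{Intersect}(A,A')$ that halts only when it has found a value occurring in both arrays. If $\langle\alpha,\beta\rangle>0$, its expected number of steps, including reads of the arrays, is*
$$\tilde O\bigl(D\,\|\alpha+\beta\|_2/\langle\alpha,\beta\rangle\bigr).$$

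## 3 Labelling components in small space

For $i<L$, a hash function keeps every node of $V_i$ with probability $1/b$, and the nodes kept form $V_{i+1}$. By Lemma 2.1, except with negligible probability,
$$|V_i|\le 2N/b^i+4\lambda^2\qquad\text{for all }i\le L. \tag{1}$$
In particular, $|V_L|\le B$. We construct a robust chain $P_i$ on every $V_i$, depending only on $V_0,\dots,V_i$. Suppose that $P_i$ is given. We first add long jumps to it and then restrict it to $V_{i+1}$.

Let $H$ be any graph on $V_i$. Sort the component of a node $x$ by distance from $x$, breaking ties by name. Let $\Gamma_q(x)$ consist of the first $\lambda^q$ nodes, or of the whole component if it is smaller. Distinct nodes $x,y$ are *$q$-mates* if $y\in\Gamma_q(x)$ and $x\in\Gamma_q(y)$. Define
$$\mathcal D_H(f)=\sum_{\{x,y\}\in H}(f(x)-f(y))^2+\sum_{q=1}^J\lambda^{-2q}\sum_{q\text{-mates }\{x,y\}}(f(x)-f(y))^2 .$$
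A node $z$ in the component of $x$ is *$q$-close* to $x$ if at most $\lambda^q$ nodes are strictly closer to $x$ than $z$ is. Every node of $\Gamma_q(x)$ is $q$-close to $x$.

**Lemma 3.1.** *If $z$ is $J$-close to $x$, then $(f(x)-f(z))^2\le\lambda^3\,\mathcal D_H(f)$ for every $f$.*

*Proof.* The case $\mathcal D_H(f)=0$ is trivial, so scale $f$ to have $\mathcal D_H(f)=1$. Let $c_q$ be the maximum of $|f(x)-f(z)|$ over all pairs with $z$ being $q$-close to $x$. A $0$-close node is at distance at most one, so $c_0\le1$.

Let $1\le q\le J$. Suppose that $x,y$ are at distance $R\ge1$ and that the ball of radius $5R$ around $x$ has at most $\lambda^q$ nodes. We claim that
$$|f(x)-f(y)|\le2c_{q-1}+2\lambda. \tag{2}$$
This is clear if one of $x,y$ is $(q-1)$-close to the other. Otherwise $X=\Gamma_{q-1}(x)$ and $Y=\Gamma_{q-1}(y)$ have exactly $\lambda^{q-1}$ nodes each, and lie within distance $R$ of $x$ and $y$, respectively.

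Any $x'\in X$ and $y'\in Y$ are at distance at most $3R$. The balls of radius $3R$ around them lie in the ball of radius $5R$ around $x$, so $x',y'$ are equal or are $q$-mates. Hence the mean of $(f(x')-f(y'))^2$ over $X\times Y$ is at most $2\lambda^{2q}/\lambda^{2q-2}=2\lambda^2$. The means of $f$ on $X$ and on $Y$ therefore differ by at most $2\lambda$. They are within $c_{q-1}$ of $f(x)$ and $f(y)$, respectively, which proves (2).

Now let $z$ be $q$-close to $x$, and take a shortest path $x=x_0,\dots,x_d=z$. The ball of radius $d-1$ around $x$ has at most $\lambda^q$ nodes, and so $d\le B$. Start with $a=0$. While $d-1-a\ge5$, move from $x_a$ to $x_{a+R}$, where $R=\lfloor(d-1-a)/5\rfloor$. The ball of radius $5R$ around $x_a$ lies in the ball of radius $d-1$ around $x$, so (2) applies to each move.

Each move multiplies $d-1-a$ by at most $8/9$. After $O(\log B)$ moves at most five edges remain. Thus $c_q\le O(\log B)\cdot(c_{q-1}+\lambda)$, which gives $c_J\le\lambda\cdot O(J\log\lambda)^J\le\lambda^{3/2}$. ∎

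From now on $H$ is random: it contains each pair $\{x,y\}$ independently with probability $1-e^{-\lambda^2P_i(x,y)}$. Algorithm 1 defines a transition matrix $Q$ on $V_i$.

> **Algorithm 1.** One step of $Q$ from $x$.
> 1. Choose $q\in\{0,\dots,J\}$ uniformly.
> 2. If $q=0$, return the result of one step of $P_i$ from $x$.
> 3. With probability $1-\lambda^{-q}$, return $x$.
> 4. Draw a fresh graph $H$ and a uniform $a\in\{1,\dots,\lambda^q\}$.
> 5. If $\Gamma_q(x)$ has an $a$-th node $y$ and $x\in\Gamma_q(y)$, return $y$. Otherwise return $x$.

For $x\ne y$ we have
$$Q(x,y)=\frac1{J+1}\Bigl(P_i(x,y)+\sum_{q=1}^J\lambda^{-2q}\Pr[x,y\text{ are }q\text{-mates}]\Bigr). \tag{3}$$
So $Q$ is a chain with the same classes as $P_i$.

**Lemma 3.2.** *Except with negligible probability, the components of $H$ are the classes of $P_i$. Moreover, for every node $v$ of a large class and every integer $T\ge2$,*
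$$\sum_{s=0}^TQ^s(v,v)\le\max\{32\lambda^6,\ 8T/B\}.$$

*Proof.* Generate $H$ in $\lambda^2$ independent rounds, each adding $\{x,y\}$ with probability $1-e^{-P_i(x,y)}$. While a class is disconnected, each of its components gains an outgoing edge in the next round with probability at least $1-e^{-1/18}$. The number of components falls by at least half the number of those that gain one. So the expected number of components beyond the first shrinks by a constant factor in every round. This proves the first statement.

Next, let $f$ be supported on at most $B$ nodes of the class of $v$. With probability at least $1/2$, the class is connected in $H$. A zero of $f$ nearest to $v$ is then $J$-close to $v$. Lemma 3.1 and (3) give
$$f(v)^2\le2\lambda^3\,\mathbb E\,\mathcal D_H(f)\le2(J+1)\lambda^5\,\mathcal E_Q(f)\le\lambda^6\,\mathcal E_Q(f). \tag{4}$$

Put $\theta=1-1/T$ and $g(x)=\sum_{s\ge0}\theta^sQ^s(v,x)$. Then $\sum_xg(x)=T$ and $(I-\theta Q)g=\mathbf 1_v$. Hence $g(v)=(1-\theta)\|g\|_2^2+\theta\,\mathcal E_Q(g)$, and so $\mathcal E_Q(g)\le2g(v)$.

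If $g(v)\ge2T/B$, then $f=\max\{g-g(v)/2,0\}$ is supported on at most $B$ nodes. Its energy is at most that of $g$, so (4) yields $g(v)^2/4\le2\lambda^6g(v)$. In either case $g(v)\le\max\{8\lambda^6,2T/B\}$. Finally, $\theta^s\ge1/4$ for $s\le T$. ∎

Let $i<L$. Call the nodes of $V_{i+1}$ *landmarks*, and put $\tau=\lambda^{16}B$.

**Lemma 3.3.** *Except with negligible probability over $V_{i+1}$, the following holds for every node $v$ of a large class and every integer $c\ge1$. The $Q$-walk from $v$ avoids the landmarks at all times $1,\dots,c\tau$ with probability at most $e^{-c\lambda^2}$.*

*Proof.* Consider the times $1,\dots,T$, where $T=4\lambda^6B$. By Lemma 3.2, a node that is visited at all is visited at most $32\lambda^6$ times in expectation. So the expected number of distinct nodes visited is at least $B/8$. As this number is at most $T$, it is at least $B/16$ with probability at least $B/(16T)=1/(64\lambda^6)$.

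The walk is independent of the hash function that selects $V_{i+1}$. A fixed set of at least $B/16$ nodes contains at least $\lambda^3/16$ landmarks in expectation. By Lemma 2.1, it contains none with negligible probability. Apply Markov's inequality and a union bound over $v$. Except for a negligible fraction of the choices of $V_{i+1}$, the walk from every $v$ meets a landmark within $T$ steps with probability at least $1/(128\lambda^6)\ge\lambda^{-7}$. Since $\tau\ge\lambda^9T$, the Markov property finishes the proof. ∎

Assume that this conclusion holds. For a large class $K$, let $K'=K\cap V_{i+1}$. An *excursion* is a $Q$-walk that starts at a landmark and stops when it next stands on a landmark. For $x,y\in K'$, let $M(x,y)$ be the probability that the excursion from $x$ ends at $y$. Reversing excursions shows that $M$ is symmetric. On $K'$ we define
$$P_{i+1}=\tfrac12(M+W^r),\qquad\text{where }W=\tfrac12(I+M)\text{ and }r=\lambda^{18}.$$
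A landmark from a small class does not move under $P_{i+1}$.

**Lemma 3.4.** *The chain $P_{i+1}$ is robust, and $K'$ is one of its classes for every large class $K$ of $P_i$.*

*Proof.* Let $S$ be a nonempty proper subset of $K'$, and let $f=\mathbf 1_S$. We first show that $\mathcal E_M(f)\ge\lambda^{-17}$.

For $v\in K$, let $\varphi(v)$ be the probability that the first landmark on the $Q$-walk from $v$, counting time zero, belongs to $S$. Put $\varphi=0$ outside $K$. Then $Q\varphi=\varphi$ on $K\setminus K'$, while $\varphi=f$ and $Q\varphi=Mf$ on $K'$. Therefore $\mathcal E_M(f)=\mathcal E_Q(\varphi)$.

Suppose that $\varphi$ takes no value in $[1/3,2/3]$. The set $\{\varphi>2/3\}$ is a nonempty proper subset of $K$. Robustness of $P_i$ and (3) give $\mathcal E_Q(\varphi)\ge1/(9\cdot18(J+1))\ge\lambda^{-17}$.

Otherwise take $v$ with $\varphi(v)\in[1/3,2/3]$. The function $\psi=\min\{\varphi,1-\varphi\}$ is supported on $U=K\setminus K'$, and $\psi(v)\ge1/3$. Let $Q_U$ be the restriction of $Q$ to $U$. Then $\gamma=(I-Q_U)^{-1}(v,v)$ is the expected number of visits to $v$ before the walk from $v$ meets a landmark. Lemmas 3.2 and 3.3 give $\gamma\le8\lambda^{16}+\gamma/2$, by separating the visits up to time $\tau$ from the later ones. By the Cauchy–Schwarz inequality for the positive definite matrix $I-Q_U$,
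$$\tfrac19\le\psi(v)^2\le\gamma\,\mathcal E_Q(\psi)\le16\lambda^{16}\,\mathcal E_Q(\varphi).$$
Again $\mathcal E_M(f)\ge\lambda^{-17}$.

Now put $g=W^rf$. Every eigenvalue $\mu$ of $W$ lies in $[0,1]$, so $1-\mu^r$ is at least $(1-\mu^r)^2$ and at least $r(1-\mu)\mu^{2r}$. Consequently,
$$\mathcal E_{W^r}(f)\ge\max\{\|f-g\|_2^2,\ r\,\mathcal E_W(g)\}.$$
If $\|f-g\|_2^2<1/9$, then $g>2/3$ on $S$ and $g<1/3$ elsewhere. In that case $r\,\mathcal E_W(g)\ge r\,\mathcal E_M(f)/18\ge1/9$. So $\mathcal E_{W^r}(f)\ge1/9$ in both cases, and $\mathcal E_{P_{i+1}}(f)\ge1/18$. ∎

We call the sets $V_0,\dots,V_L$ *good* if they satisfy (1) and the conclusion of Lemma 3.3 holds on every level. They are good except with negligible probability. The chains are defined only for good sets, but the procedures below can be run for any sets.

**Lemma 3.5.** *For $i\le L$ there is a small-space procedure $\mathrm{Step}_i(x)$, for $x\in V_i$, with worst-case time $\tilde O(N^{2\delta}b^i)$. It always returns a node of $V_i$ from the same component of $G$ as $x$. If the sets are good, its output distribution is negligibly far from $P_i(x,\cdot)$.*

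*Proof.* The case $i=0$ is immediate. Here and below, elementary distributions are sampled with negligible error from $\tilde O(1)$ coins. We implement $\mathrm{Step}_{i+1}$ by calls to $\mathrm{Step}_i$, and first analyse it as if these calls were exact.

The graph $H$ is revealed on demand. To *expand* a node $x$, we draw a Poisson number, of mean $\lambda^2$, of independent $P_i$-steps from $x$. We join $x$ to every other node so obtained that has not been expanded yet. The numbers of steps ending at different nodes $y$ are independent Poisson variables of means $\lambda^2P_i(x,y)$. As $P_i$ is symmetric, this generates $H$ correctly in any order of expansions. Truncating the Poisson number at $2\lambda^2$ causes a negligible error.

Breadth-first search finds $\Gamma_q(x)$ with fewer than $\lambda^q$ expansions. So lines 4–5 of Algorithm 1 need at most $2\lambda^q$ expansions in one copy of $H$, after which the copy is discarded.

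The procedure $\mathrm{Step}_{i+1}(x)$ first searches a fresh $H$ from $x$ until it finds more than $B$ nodes or exhausts the component. If the component has at most $B$ nodes, it returns $x$. By Lemma 3.2, this recognises small classes with negligible error. Otherwise it simulates $\frac12(M+W^r)$, which takes at most $r$ excursions.

Except with negligible probability, these excursions have at most $r\tau$ steps in total (Lemma 3.3), and at most $2r\tau\lambda^{-q}$ of the steps reach line 4 with a given $q$ (Lemma 2.1). The number of calls to $\mathrm{Step}_i$ is then at most
$$2\lambda^2B+r\tau+8J\lambda^2r\tau\le\lambda^3r\tau=\lambda^{40}b .$$
The procedure gives up and returns $x$ rather than exceed $r\tau$ steps or $\lambda^{40}b$ calls.

The worst-case times satisfy $T_{i+1}\le\lambda^{40}b\,T_i+\tilde O(1)$, so $T_i=\tilde O(N^{2\delta}b^i)$. The errors satisfy the same recurrence with a negligible additive term, so they stay negligible. Each level of the recursion stores $\tilde O(B)$ bits. Every node that the procedure handles is reached from $x$ by calls to $\mathrm{Step}_i$, and hence lies in the component of $x$. ∎

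We now send nodes up the levels. For every node $z$ we introduce a marked copy $\bar z$, called a *final value*.

> **Algorithm 2.** $\mathrm{Hook}_i(x)$, for $x\in V_i$ and $i\le L$.
> 1. Search a fresh $H$ from $x$, stopping if more than $B$ nodes are found.
> 2. If the component has at most $B$ nodes, return $\bar z$ for its smallest node $z$.
> 3. If $i<L$, run the $Q$-walk from $x$ for at most $\tau$ steps. If it meets $V_{i+1}$, counting time zero, return the first such node.
> 4. Return $\bar x$.

This makes $\tilde O(1)$ calls to $\mathrm{Step}_i$. We turn it into a function $h_i$ by generating its coins as in Lemma 2.2, with the seed given by a hash function of $x$. Every level has its own hash function. Set $h_i(\bar z)=\bar z$, and define
$$\rho_{i,k}=h_{k-1}\circ\dots\circ h_i,\qquad \ell_i=\rho_{i,L+1}.$$
The *label* of a node $e$ is the final value $\ell_0(e)$.

The verification will need to know where two edges with a common endpoint are sent. Fix good sets. For distinct $x,y\in V_i$, let
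$$w_i(x,y)=\sum_{e,e'}P_0(e,e')\Pr[\rho_{0,i}(e)=x\text{ and }\rho_{0,i}(e')=y].$$

**Lemma 3.6.** *Up to a negligible additive term, $w_i(x,y)\le(\lambda^{20}b)^iP_i(x,y)$.*

*Proof.* For $i=0$ we have equality. The function $h_i$ is independent of $\rho_{0,i}$, and its values at distinct nodes are independent. Hence
$$w_{i+1}(x,y)=\sum_{u\ne v}w_i(u,v)\Pr[h_i(u)=x]\Pr[h_i(v)=y].$$
For $u$ in a large class, let $\pi_u$ be the distribution of the first landmark on the $Q$-walk from $u$, counting time zero. For $u$ in a small class, let $\pi_u=0$. Then $\Pr[h_i(u)=x]$ is negligibly far from $\pi_u(x)$.

Join a reversed walk from $u$ to its first landmark $x$, a step from $u$ to $v$, and a walk from $v$ to its first landmark $y$. The result is an excursion from $x$ to $y$ with one distinguished step. Since $Q$ is symmetric, $\sum_{u\ne v}\pi_u(x)Q(u,v)\pi_v(y)$ is at most the sum, over the excursions from $x$ to $y$, of probability times length. By Lemma 3.3, this is at most $\tau M(x,y)$ plus a negligible term.

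Finally, $P_i\le(J+1)Q$ and $M\le2P_{i+1}$ entrywise, and $2(J+1)\tau\le\lambda^{20}b$. The lemma follows by induction. ∎

We call the labelling *consistent* if the sets are good and every $\rho_{i,k}$ maps each class of $P_i$ either into one class of $P_k$ or to one final value. A consistent labelling is constant on every component of $G$.

**Theorem 3.7.** *For every choice of the hash functions, $\rho_{i,k}$ can be evaluated in $\tilde O(N^{2\delta}b^k)$ time and small space, and its value is a node, possibly marked, from the same component as its argument. Except with negligible probability, the labelling is consistent.*

*Proof.* The first statement follows from Lemmas 2.2 and 3.5. For the second, take a union bound over all levels and nodes. Except with negligible probability, $h_i$ maps every small class to its marked minimum and every large class $K$ into $K\cap V_{i+1}$. The latter is a class by Lemma 3.4, and all classes on level $L$ are small. ∎

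## 4 Verifying labels in subquadratic time

Call two nodes *consecutive* if they are next to each other in some adjacency array. There are at most $2m$ consecutive pairs. The labels are constant on every component if and only if they agree on all these pairs. A label costs $\tilde O(N^{1+2\delta})$ time, so we must handle most pairs without computing their labels.

Let $j$ and $k$ be the smallest integers with $b^j\ge N^{1/2}$ and $b^k\ge N^{2/3}$, and put
$$t=\lceil N^{1/6}\rceil,\qquad\nu=\lceil3N^{1/3}\rceil,\qquad D=100\lambda^2\nu .$$
By (1), we have $|V_j|=O(N^{1/2})$ and $|V_k|\le\nu$.

For $x\in V_j$, let $\sigma_x$ be the distribution after $t$ steps of the lazy chain $(I+P_j)/2$ from $x$. For $a\in\{1,\dots,D\}$, let $y(x,a)$ be the result of simulating these steps with $\mathrm{Step}_j$. The coins come from Lemma 2.2, with the seed given by a new hash function of $(x,a)$. The *list of $x$* is the array
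$$A_x[a]=\rho_{j,k}(y(x,a)),\qquad a=1,\dots,D.$$
The lists are not stored. An entry is recomputed when needed, in time
$$\tilde O\bigl(N^{2\delta}(tb^j+b^k)\bigr)=\tilde O(N^{2/3+2\delta}). \tag{5}$$

Let $p_x$ be the image of $\sigma_x$ under $\rho_{j,k}$. We call the lists *faithful* if, for every $x\in V_j$:

- all nodes $y(x,a)$ lie in the class of $x$; and
- the number of occurrences of each value $z$ in $A_x$ differs from $Dp_x(z)$ by at most $Dp_x(z)/2+5\lambda^2$.

Fix a consistent labelling. The nodes $y(x,a)$ are $\lambda^2$-wise independent, and each has a distribution negligibly far from $\sigma_x$. By Lemma 2.1 and a union bound, the lists are faithful except with negligible probability.

We compare distributions by $\Delta(p,q)=\sum_z(\sqrt{p(z)}-\sqrt{q(z)})^2$. Its square root is a metric. Applying the same function or the same random transition to both distributions does not increase $\Delta$. Put $\eta(x,x')=\Delta(\sigma_x,\sigma_{x'})$ for $x,x'\in V_j$, and put $\eta=0$ if either argument is final.

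**Lemma 4.1.** *Suppose that the labelling is consistent and the lists are faithful. Let $x,x'$ lie in one class of $P_j$, and let $\eta=\eta(x,x')\le1/8$. Then $\mathrm{Intersect}(A_x,A_{x'})$ halts after $\tilde O(\sqrt\nu+\nu\eta)$ steps in expectation.*

*Proof.* Write $p=p_x$ and $q=p_{x'}$, so that $\Delta(p,q)\le\eta$. Both distributions and both lists take their values in a common set of size at most $\nu$. Let $u=\min\{p,q\}$ coordinatewise.

Where $\max\{p,q\}\le4u$, we have $p+q\le5u$. Elsewhere $(\sqrt p-\sqrt q)^2\ge\max\{p,q\}/4\ge(p+q)/8$. Thus
$$p+q\le5u+v\qquad\text{for some }v\ge0\text{ with }\|v\|_2\le\|v\|_1\le8\eta .$$
Summing the coordinates gives $\|u\|_1\ge1/5$. Hence $\|u\|_2\ge1/(5\sqrt\nu)$, and by the choice of $D$ we have $5\lambda^2\sqrt\nu\le D\|u\|_2/4$.

Let $\alpha,\beta$ count the occurrences of values in the two lists. Faithfulness gives
$$\sqrt{\langle\alpha,\beta\rangle}\ge\|\min\{\alpha,\beta\}\|_2\ge\tfrac12D\|u\|_2-5\lambda^2\sqrt\nu\ge\tfrac14D\|u\|_2$$
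and
$$\|\alpha+\beta\|_2\le\tfrac32D\,(5\|u\|_2+8\eta)+10\lambda^2\sqrt\nu\le8D\|u\|_2+12D\eta .$$
By Lemma 2.3, the expected number of steps is $\tilde O(1/\|u\|_2+\eta/\|u\|_2^2)=\tilde O(\sqrt\nu+\nu\eta)$. ∎

The term $\nu\eta$ accounts for values that are frequent in only one list, which cause useless collisions. Because of it, we need $\eta$ to be polynomially small on average. This comes from the following lemma, proved in Appendix A.

**Lemma 4.2** (after Benjamini et al. [8]). *For good sets, $\sum_{x,x'\in V_j}P_j(x,x')\,\eta(x,x')\le12|V_j|\ln N/t$.*

For nodes $e,e'\in V_0$, write $\eta_{e,e'}=\eta(\rho_{0,j}(e),\rho_{0,j}(e'))$. Let $Z=\sum_{e,e'}P_0(e,e')\,\eta_{e,e'}$.

**Lemma 4.3.** *For good sets, $\mathbb E\,Z=\tilde O(N^{5/6+\delta})$. If the labelling is consistent, the sum of $\eta_{e,e'}$ over all consecutive pairs is at most $8Z$.*

*Proof.* By Lemmas 3.6 and 4.2, up to a negligible term,
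$$\mathbb E\,Z=\sum_{x\ne x'}w_j(x,x')\,\eta(x,x')\le(\lambda^{20}b)^j\cdot\frac{12|V_j|\ln N}{t}=\tilde O(N^{5/6+\delta}).$$

Let $e_1,\dots,e_d$ be the edges at one vertex, in the order of its array. By consistency, their images under $\rho_{0,j}$ are either all final or all in $V_j$. In both cases $\eta_{e_a,e_{a+1}}\le2\eta_{e_a,e_c}+2\eta_{e_{a+1},e_c}$ for every $c$. Averaging over $c$ and summing over $a$ gives
$$\sum_{a<d}\eta_{e_a,e_{a+1}}\le\frac4d\sum_{a,c}\eta_{e_a,e_c}.$$
By the definition of $P_0$, the right-hand sides add up to $8Z$ over all vertices. ∎

Algorithm 3 checks the lists first and the consecutive pairs afterwards.

> **Algorithm 3.** $\mathrm{Verify}$.
> 1. Count the nodes of every $V_i$, and reject if (1) fails.
> 2. For every $x\in V_j$ and $a\le D$, reject if $\ell_j(x)\ne\ell_j(y(x,a))$.
> 3. For every consecutive pair $e,e'$, compute $x=\rho_{0,j}(e)$ and $x'=\rho_{0,j}(e')$. If $x\ne x'$, then:
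>    - reject if $x$ or $x'$ is final;
>    - otherwise run $\mathrm{Intersect}(A_x,A_{x'})$ and the evaluation of both $\ell_j(x)$ and $\ell_j(x')$, alternating machine instructions until one of the two computations halts;
>    - reject if the evaluation halts first and the two values differ.
> 4. Accept.

**Lemma 4.4.** *For every choice of the hash functions and coins, if $\mathrm{Verify}$ accepts, then two nodes have the same label exactly when they lie in the same component of $G$.*

*Proof.* By Theorem 3.7, nodes with equal labels lie in the same component. Conversely, consider a consecutive pair $e,e'$. Its labels are $\ell_j(x)$ and $\ell_j(x')$. They are equal if $x=x'$ or if they were compared directly. In the remaining case, $\mathrm{Intersect}$ found $A_x[a]=A_{x'}[a']$. As $\ell_j=\ell_k\circ\rho_{j,k}$, line 2 guarantees that
$$\ell_j(x)=\ell_j(y(x,a))=\ell_k(A_x[a])=\ell_k(A_{x'}[a'])=\ell_j(y(x',a'))=\ell_j(x').$$
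So the labels agree on all consecutive pairs. ∎

**Theorem 4.5.** *For every $\varepsilon\in(0,1)$, there is an errorless algorithm that decides $s$–$t$ connectivity in an undirected graph and outputs exactly one vertex of each connected component. It runs in $O_\varepsilon((n+m)^{11/6+\varepsilon})$ expected time and always uses at most $\log^{O(1/\varepsilon)}n$ bits of space.*

*Proof.* An *attempt* draws all hash functions and runs $\mathrm{Verify}$ for at most $N^{11/6+\varepsilon}$ instructions. We make independent attempts until one accepts. All procedures work in small space, and we can take $J=O(1/\varepsilon)$.

Let $\mathcal G$ be the event that the labelling is consistent and the lists are faithful. It fails with negligible probability, and on $\mathcal G$ the procedure $\mathrm{Verify}$ never rejects. We bound its running time on $\mathcal G$, ignoring the time limit.

Line 1 takes $\tilde O(N)$ time. Line 2 evaluates $2D|V_j|=\tilde O(N^{5/6})$ labels, which takes $\tilde O(N^{11/6+2\delta})$ time.

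In line 3, computing $x$ and $x'$ takes $\tilde O(N^{1/2+2\delta})$ time per pair. If they differ, they lie in one class of $P_j$. When $\eta_{e,e'}\le1/8$, Lemma 4.1 and (5) bound the expected time for the pair by
$$\tilde O\bigl(N^{2/3+2\delta}(N^{1/6}+N^{1/3}\eta_{e,e'})\bigr)=\tilde O\bigl(N^{5/6+2\delta}+N^{1+2\delta}\eta_{e,e'}\bigr).$$
When $\eta_{e,e'}>1/8$, the direct evaluation halts within the same bound. By Lemma 4.3, line 3 takes $\tilde O(N^{11/6+2\delta}+N^{1+2\delta}Z)$ time in expectation over the coins of $\mathrm{Intersect}$.

Now average over the hash functions, using Lemma 4.3 again. The running time multiplied by the indicator of $\mathcal G$ has expectation $\tilde O(N^{11/6+3\delta})$. Since $3\delta<\varepsilon$, Markov's inequality shows that an attempt accepts with probability at least $1/2$. So we make at most two attempts in expectation.

Once an attempt accepts, its labels are correct by Lemma 4.4. Isolated vertices are handled directly. Two other vertices are connected exactly when the first edges of their arrays have equal labels.

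To report the components, we scan the nodes. For a node $z$, let $i$ be the largest index with $z\in V_i$. We output the smaller endpoint of $z$ if $\rho_{0,i+1}(z)=\bar z$, in which case $\bar z$ is the label of its component.

Conversely, suppose that $\bar z$ is the label of a component. Then $z$ lies in this component, so $\ell_0(z)=\bar z$. A function $h_{i'}$ creates final values only for nodes of $V_{i'}$. Hence $\bar z$ is created on a level $i'\le i$, and the test succeeds. Every component is therefore reported exactly once. By (1), which line 1 has checked, the scan takes $\tilde O(N)+\sum_i|V_i|\cdot\tilde O(N^{2\delta}b^i)=\tilde O(N^{1+2\delta})$ time. ∎

## A Entropy bound by Benjamini et al.

The argument below is that of [8], specialised to a finite symmetric chain.

*Proof of Lemma 4.2.* Let $R=(I+P_j)/2$ and $\sigma_x^s=R^s(x,\cdot)$. Let $\Phi_s$ be the sum of the entropies of $\sigma_x^s$ over $x\in V_j$, with natural logarithms. We have $\sigma_x^{s+1}=\sum_yR(x,y)\sigma_y^s$, and $R$ is doubly stochastic. Hence
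$$\Phi_{s+1}-\Phi_s=\sum_{x,y}R(x,y)\,\mathrm{KL}(\sigma_y^s\,\|\,\sigma_x^{s+1}).$$
By Jensen's inequality, $\mathrm{KL}(p\|q)\ge-2\ln\sum_z\sqrt{p(z)q(z)}\ge\Delta(p,q)$. Since $\Phi_0=0$ and $\Phi_t\le|V_j|\ln N$, some $s<t$ satisfies
$$\xi:=\sum_{x,y}R(x,y)\,\Delta(\sigma_y^s,\sigma_x^{s+1})\le|V_j|\ln N/t .$$
As $R(x,x)\ge1/2$, we also have $\sum_x\Delta(\sigma_x^s,\sigma_x^{s+1})\le2\xi$. The triangle inequality through $\sigma_x^{s+1}$ gives
$$\sum_{x,y}R(x,y)\,\Delta(\sigma_x^s,\sigma_y^s)\le2\cdot2\xi+2\xi=6\xi .$$
The remaining $t-s$ steps do not increase $\Delta$, and $P_j\le2R$ entrywise. ∎

## B Collision finding by Chen et al.

Beame et al. [6] find equal entries of an array by cycle detection, using a random oracle. Chen et al. [11] replace the oracle by a pseudorandom hash family, whose analysis was simplified by Lyu and Zhu [21]. We need the following statement from [11, Section 4].

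Let $C$ be an array of length $d\le N^{O(1)}$ with $O(\log N)$-bit entries. Let $F$ be the sum of the squared multiplicities of its values. A function $\phi$ from values to $\{1,\dots,d\}\cup\{\star\}$ and a starting index define an *orbit*: we iterate $a\mapsto\phi(C[a])$ and stop if we reach $\star$.

There are families of such functions, indexed by a depth of at most $\log_2d$, with seed length and evaluation time polylogarithmic in $N$. For a suitable depth $\log_2(d/\sqrt F)-O(1)$, a random function of the family and a uniform starting index satisfy the following:

1. Every index belongs to the orbit with probability $O(1/\sqrt F)$.
2. Any two distinct indices with equal entries both belong to the orbit with probability $\Omega(1/F)$.

Lemma 2.3 follows by summing over the useful pairs, as is also done in [15].

*Proof of Lemma 2.3.* Let $C$ be the concatenation of $A$ and $A'$, so that $d=2D$ and $F=\|\alpha+\beta\|_2^2$. An orbit is a path, possibly ending in a cycle. It therefore contains at most one pair of distinct indices with equal entries. Floyd's cycle-finding algorithm recovers this pair in small space, with a number of reads linear in the size of the orbit.

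A *trial* draws a function and a starting index, looks for this pair, and succeeds if it finds equal entries with one index in each array. For the right depth, a trial takes $\tilde O(d/\sqrt F)$ expected steps. There are $\langle\alpha,\beta\rangle$ useful pairs, and the events that they lie in the orbit are disjoint. So a trial succeeds with probability $\Omega(\langle\alpha,\beta\rangle/F)$.

If the right depth is not positive, then $F=\Omega(d^2)$. In this case, comparing one random entry of each array is a trial with the same guarantees.

By Wald's identity, independent trials succeed after $\tilde O(d\sqrt F/\langle\alpha,\beta\rangle)$ expected steps. Since $F$ is unknown, we interleave the $O(\log d)$ kinds of trials step by step. This multiplies the time and the space by a logarithmic factor. ∎
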